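\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\tb}{{\tt tb}}
\newcommand{\rot}{{\tt rot}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\xist}{\xi_{\mathrm{st}}}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Cont}{Cont}

\begin{document}

\title[Isotopy classes of exceptional rational unknots]{Isotopy classes of
exceptional rational unknots in lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the coarse equivalence class of every exceptional Legendrian
rational unknot in every lens space contains infinitely many Legendrian
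isotopy classes. The contact mapping class group of the ambient manifold
contains an infinite dihedral group. The knots are distinguished by
one-parameter Seiberg--Witten invariants. The result includes the
$3$-sphere, where it contradicts published upper bounds.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the gap between two equivalence relations on
Legendrian rational unknots in lens spaces: Legendrian isotopy, and
\emph{coarse equivalence}, which only asks for a contactomorphism taking one
knot to the other. We consider knots in overtwisted contact structures.
Such a knot is \emph{exceptional} (or non-loose) if its complement is tight,
and \emph{loose} otherwise.

The coarse classification of exceptional rational unknots is complete. It
was obtained by Eliashberg and Fraser~\cite{elfr09} for $S^3$, by Geiges and
Onaran~\cite{geon15} for $L(p,1)$ and $L(5,2)$, and by Chatterjee, Etnyre, Min
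and Mukherjee~\cite{cemm} for all $L(p,q)$. Much less is known about isotopy.
Min~\cite{min} has settled the isotopy problem in tight lens spaces. In the
overtwisted case the closest work is that of Vogel~\cite{voge18} on $S^3$, who
found coarsely equivalent exceptional unknots that are not isotopic.
The $h$-principle of Fern\'andez~\cite{fern} for contactomorphism groups
does not apply to rational homology spheres.

We determine the number of isotopy classes in each coarse class, for all
lens spaces: it is always countably infinite. More precisely, for any
exceptional rational unknot $L_0$ we construct a contactomorphism $\varphi$,
smoothly isotopic to the identity, such that the knots $\varphi^n(L_0)$,
$n\in\Z$, are pairwise not Legendrian isotopic (Theorem~\ref{thm:main}). It is
the product of two contactomorphisms $\delta_{\pm}$ that generate a subgroup
$\Z_2*\Z_2$ of the contact mapping class group. We do not compute the whole
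group.

For $S^3$ this disagrees with the statements in~\cite{voge18} that there are
exactly two isotopy classes in each coarse class, and that the contact
mapping class group has order four. No result of that paper is used here. In
Section~\ref{section:sphere} we give a reason, independent of gauge theory,
why those two statements cannot both hold.

The proof goes as follows. A hypothetical Legendrian isotopy is recorded by a
finite Legendrian link, and from this link we build a closed $4$-manifold
whose Seiberg--Witten moduli space has dimension~$-1$. Certain surfaces in this
manifold have an integer \emph{level}. An exceptional knot gives rise to a
sphere whose two orientations have adjacent levels. The map $\delta_+$ acts
like the reflection of $\Z$ in one of these levels, and $\delta_-$ like the
reflection in the other, so that $\varphi$ acts as a translation.

Several ingredients are borrowed. Contactomorphisms like $\delta_{\pm}$ go
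back to Dymara~\cite{dyma01}. The one-parameter invariants, and their use on a
product of two reflections, are due to Ruberman~\cite{rube98,rube01}.
Konno~\cite{konn22} and Baraglia~\cite{bara} have combined such invariants with
surfaces violating the adjunction inequality, following~\cite{krmr94}. Turning
Legendrian knots into surfaces in closed symplectic manifolds is an idea from
\cite{akma97,lima97}. The decisive sign is the one found by
Donaldson~\cite{dona90} and exploited in~\cite{clo97}; a related sign occurs
in the invariant of Mu\~noz-Ech\'aniz~\cite{muno24} for families of contact
structures.

The paper is organised as follows. Section~\ref{section:unknots} collects what
we need about rational unknots, and Section~\ref{section:delta} defines
$\delta_{\pm}$. Levels and homology orientations are discussed in Sections
\ref{section:levels} and~\ref{section:orient}, and they are brought to bear on
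Legendrian knots in Section~\ref{section:capped}. The main theorem is stated
and proved in Section~\ref{section:lens}, and Section~\ref{section:sphere}
comments on $S^3$. Two analytic lemmas are proved in
Section~\ref{section:compute}.

\section{Exceptional rational unknots}
\label{section:unknots}
Throughout, $M=L(p,q)$ with $p\geq 1$, so that $S^3$ counts as a lens space,
and $\xi$ is an overtwisted contact structure on~$M$. Contact structures are
positive and cooriented, contactomorphisms preserve the coorientation, and
knots are oriented. A \emph{rational unknot} is the core of a solid torus in a
genus~$1$ Heegaard splitting. We write $\tb_{\Q}$ for the rational
Thurston--Bennequin invariant, as in~\cite{geon15}, and $S_{\pm}$ for the two
stabilisations.

The next lemma can be read off from~\cite{cemm}. We derive it directly from
the classification of tight structures on solid tori and lens spaces by
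Giroux~\cite{giro00} and Honda~\cite{hond00}.

\begin{lem}
\label{lem:farey}
Let $L\subset(M,\xi)$ be an exceptional rational unknot.

{\rm (a)} We have $\tb_{\Q}(L)>0$.

{\rm (b)} $L$ is a stabilisation of an exceptional rational unknot.

{\rm (c)} If $\tb_{\Q}(L)>1$, Legendrian surgery along $L$ yields a tight lens
space.
\end{lem}

\begin{proof}
Write $M=V_1\cup V_2$, where $V_1$ is a standard neighbourhood of~$L$.
Normalise slopes on $\partial V_1$ so that the meridian of $V_1$ has
slope~$\infty$, that of $V_2$ has slope~$0$, and the slope of a framing curve
is its rational linking number with~$L$. The dividing slope is then
$t=\tb_{\Q}(L)$, and $t\neq 0$ because $V_2$ is tight. Let $I$ be the closed
arc of slopes that starts at $t$ and increases to~$0$, passing through
$\infty$ if $t>0$. The contact structure on $V_2$ is described by the minimal
Farey path $v_0=0,v_1,\ldots,v_k=t$ in~$I$, with a sign on each edge but the
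first.

Suppose we glue to $V_2$ a standard neighbourhood $V'$ of a Legendrian knot,
with meridional slope $v\notin I$. We claim that the result is a tight lens
space. The slope $v$ is adjacent to~$v_k$. If $k\geq 2$ and $v$ is also
adjacent to $v_{k-1}$, then the union of $V'$ and the last basic slice of
$V_2$ is the standard neighbourhood of a destabilisation, whatever the sign
of the slice. So we may delete~$v_k$. After finitely many steps, either the
path $v_0,\ldots,v_k,v$ is minimal, or $k=1$. In both cases the decorated path
describes one of the tight structures of Giroux and Honda.

If $t<0$, the claim applies to $v=\infty$ and shows that $\xi$ is tight. This
proves~(a). If $t>1$, it applies to $v=t-1$, which proves~(c). Finally, $t+1$
lies in the interior of $I$, so $V_2$ contains a basic slice with slopes $t$
and $t+1$ along its boundary. Adding this slice to $V_1$ gives the standard
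neighbourhood of a destabilisation of~$L$, whose exterior is contained
in~$V_2$. This proves~(b).
\end{proof}

\section{Two contactomorphisms}
\label{section:delta}
From now on, $L\subset(M,\xi)$ is an exceptional rational unknot with
$\tb_{\Q}(L)>1$, and $m$ is an integer with $2m\geq\tb_{\Q}(L)$. Let $V$ be a
standard neighbourhood of $L$, and $L'\subset V$ a Legendrian push-off.
Stabilising inside a small neighbourhood of $L'$ we obtain the knots
\[ L_{\pm}=S_{\pm}^{2m}(L')\subset V\setminus L.\]
They are loose by Lemma~\ref{lem:farey}(a). So we can choose standard
neighbourhoods $V_{\pm}\subset V\setminus L$ of $L_{\pm}$, and open balls
$U_{\pm}\subset M\setminus V_{\pm}$ containing overtwisted
discs~$\Delta_{\pm}$.

A \emph{twist} is a loop of plane fields on $M$, based at $\xi$, that is
constant outside some ball and represents there the non-trivial element of
\[ \pi_1(\Omega^3S^2)=\pi_4(S^2)=\Z_2.\]
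Since $M$ is connected, any two twists are homotopic.

By Eliashberg's theorem~\cite{elia89}, the space of contact structures that
agree with $\xi$ near $\Delta_{\pm}\cup(M\setminus U_{\pm})$ is weakly homotopy
equivalent, via inclusion, to the corresponding space of plane fields. Hence a
twist in a ball in $U_{\pm}\setminus\Delta_{\pm}$ is homotopic to a loop
$\xi_{\pm,t}$ in this space of contact structures. Gray stability gives an
isotopy $\delta_{\pm,t}$, $t\in[0,1]$, supported in $U_{\pm}$, with
$\delta_{\pm,0}=\mathrm{id}$ and $\delta_{\pm,t}^*\xi=\xi_{\pm,t}$. We put
\[ \delta_{\pm}=\delta_{\pm,1},\qquad \varphi=\delta_-\delta_+.\]
These are contactomorphisms of $(M,\xi)$. By the same theorem the loop
$\xi_{\pm,t}$, traversed twice, is contractible through contact structures.
Therefore $\delta_{\pm}^2$ is contact isotopic to the identity.

\section{Levels}
\label{section:levels}
In this section $X$ is a closed, oriented, simply connected $4$-manifold with
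$b^+(X)\geq 3$, and $\fs$ is a spin$^c$ structure on $X$ whose first Chern
class $c_1$ satisfies
\[ d(\fs):=\tfrac14\bigl(c_1^2-2\chi(X)-3\sigma(X)\bigr)=-1.\]
We fix a homology orientation $\fo$, that is, an orientation of a maximal
positive subspace $H^+(X)\subset H^2(X;\R)$.

\subsection{The one-parameter invariant}
By \emph{data} we mean a pair $h=(g,\eta)$ of a metric and a real $2$-form.
The associated Seiberg--Witten equations are
\[ D_A\Phi=0,\qquad (F_A+\rmi\eta)^+=q(\Phi).\]
We call $h$ \emph{void} if they have no solution, reducible or irreducible.
Generic data are void. For void $h_0,h_1$, the signed count of solutions over
a generic path from $h_0$ to $h_1$ is an integer $\SW(h_0,h_1)$ that does not
depend on the path \cite{rube98}, \cite[Section~2]{rube01}. It is additive
under concatenation, and it vanishes if $h_0$ and $h_1$ are joined by a path of
void data. We fix void data $h_*$ and define the \emph{level} of void data $h$
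as $\ell(h)=\SW(h_*,h)$.

\subsection{Critical surfaces}
Let $\Sigma\subset X$ be a closed, connected, oriented, embedded surface with
$[\Sigma]\neq 0$ and $\Sigma\cdot\Sigma=0$. We call $\Sigma$ \emph{critical}
if
\begin{itemize}
\item[(i)] $\Sigma$ is a sphere and $c_1(\Sigma)=0$, or
\item[(ii)] $\Sigma$ has genus $\gamma\geq1$ and $c_1(\Sigma)>2\gamma-2$.
\end{itemize}
In case (i) the surface $-\Sigma$ is critical, too.

Equip the boundary of a tubular neighbourhood of $\Sigma$ with the locally
product metric defined by a flat connection, fibres of length~$1$, and a
metric of constant curvature and area $1$ on~$\Sigma$. Data $(g,\eta)$ are
\emph{adapted} to $\Sigma$ if $g$ contains a cylinder of length $R$ over this
$3$-manifold, and $\eta$ is as follows. In case (ii) we take $\eta=0$. In
case~(i), $\eta$ is a closed form that equals $-\varepsilon$ times the area
form of $\Sigma$ on the cylinder, where $\varepsilon>0$ is a small universal
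constant. Such a form exists since $[\Sigma]\neq0$. In both cases the class
\[ a:=2\pi c_1-[\eta]\]
satisfies $a(\Sigma)>0$. We regard $R$ as variable, with the data outside the
cylinder held fixed.

The following version of the argument in~\cite{krmr94} is proved in
Section~\ref{section:compute}.

\begin{lem}
\label{lem:void}
Data adapted to a critical surface are void for $R\geq R_0$. The bound $R_0$
can be chosen uniformly for compact families of the remaining choices. If the
metric also contains a round neck $[0,T]\times S^3$ on which $\eta=0$, then
$R_0$ can be chosen independently of $T$, and it also works for finite energy
solutions on the cylindrical end manifold containing $\Sigma$ that arises for
$T=\infty$.
\end{lem}

The space of choices is connected. So the level of adapted data with $R$ large
is an integer $\ell(\Sigma)$ that depends only on the isotopy class of the
\emph{oriented} surface~$\Sigma$.

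\subsection{Sphere bundles as summands}
Suppose that $X=X_0\#N$, where $N$ is an $S^2$-bundle over $S^2$ and
$(c_1|_N)^2=0$. Write $N^{\circ}\subset X$ for the punctured copy of $N$, and
$N^{\infty}$ for $N^{\circ}$ with a round cylindrical end attached. On
$N^{\infty}$ we use compactly supported forms $\eta$ and solutions of finite
energy; see \cite[Chapter~4]{nico00} for the analysis.

Declare one component of the positive cone in $H^2(N;\R)$ to be
\emph{forward}. For a metric $g$ on $N^{\infty}$, let $\omega_g$ be the
self-dual harmonic form of $L^2$-norm $1$ whose class is forward. A reducible
solution exists if and only if
\[ w(g,\eta):=2\pi c_1\cdot[\omega_g]-\int\eta\wedge\omega_g\]
vanishes. The irreducible moduli space has formal dimension $-2$, so it is
empty over a generic path. The sets $\{w>0\}$ and $\{w<0\}$ are connected.
Hence two void data on $N^{\infty}$ with the same sign of $w$ are joined by a
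path of void data.

Now glue a compact family of void data on $N^{\infty}$ to any compact family of
data on the other summand, along a neck of length~$T$. The resulting data on
$X$ are void for $T$ large. Indeed, solutions with $T\to\infty$ would
subconverge on $N^{\infty}$ to a solution of finite energy. Thus the two signs
of $w$ determine two levels $\ell_+(N)$ and $\ell_-(N)$. They are exchanged if
we choose the other cone.

\begin{lem}
\label{lem:side}
Let $\Sigma\subset N^{\circ}$ be a critical surface whose class lies in the
boundary of the forward cone. Then $\ell(\Sigma)=\ell_+(N)$. In particular,
critical surfaces $\Sigma,\Sigma'\subset N^{\circ}$ with
$\Sigma\cdot\Sigma'>0$ have the same level.
\end{lem}

\begin{proof}
Choose data adapted to $\Sigma$ with $\eta$ supported in the interior
of~$N^{\circ}$. By Lemma~\ref{lem:void}, for $R$ large they are void for every
length $T$ of the neck, and void on~$N^{\infty}$. It remains to show that
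$w=a\cdot[\omega_g]$ is positive for $R$ large.

Identify homology and cohomology. Let $\Sigma^*\in H_2(N;\R)$ be the null class
with $\Sigma\cdot\Sigma^*=1$. Then $[\omega_g]=x\Sigma+y\Sigma^*$ with $x,y>0$
and $2xy=1$. The Cauchy--Schwarz inequality on each slice of the cylinder
shows that every closed $2$-form $\alpha$ satisfies
\begin{equation}
\label{eqn:slice}
\|\alpha\|_{L^2}^2\geq R\,\Bigl(\int_{\Sigma}\alpha\Bigr)^2.
\end{equation}
For $\alpha=\omega_g$ this reads $Ry^2\leq1$. So $y\to0$ and $x\to\infty$ as
$R\to\infty$, and $w=x\,a(\Sigma)+y\,a(\Sigma^*)$ becomes positive.

The last assertion holds because null classes with positive product lie in the
boundary of the same cone.
\end{proof}

The spin$^c$ structure $\fs_0$ induced on $X_0$ has $d(\fs_0)=0$. Define a
homology orientation $\fo_0$ of $X_0$ by $\fo=[\omega_g]\wedge\fo_0$. We use
Ruberman's gluing formula \cite{rube98,rube01} in the following form.

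\begin{prop}[Ruberman]
\label{prop:glue}
We have $\ell_+(N)-\ell_-(N)=c\cdot\SW(X_0,\fs_0,\fo_0)$ with a sign $c=\pm1$
that, for given $N$, $\fs|_N$, forward cone and $b^+(X)$, does not depend
on~$X_0$.
\end{prop}

Detailed accounts of the gluing are given in \cite[Section~7]{bako20} and
\cite[Theorem~5.4]{auru}. Since the sign matters to us, we recall its origin.
Take a generic path of data on $N^{\infty}$ along which $w$ crosses zero once,
in the positive direction. The only solution over this path is one reducible.
Its Dirac operator has index $\bigl((c_1|_N)^2-\sigma(N)\bigr)/8=0$ and is
invertible. The remaining cokernel $\R\omega_g$ is killed by the parameter of
the path. So the gluing is unobstructed, and for a long neck it identifies the
parametrised moduli space of $X$ with the moduli space of~$X_0$. The
determinant line at a glued solution is the product of the lines of the two
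summands. The factor coming from $N$ is oriented by the complex structure of
the Dirac operator and the direction of the crossing, neither of which
involves~$X_0$.

\section{Homology orientations}
\label{section:orient}
Let $(X,J)$ be a closed almost complex $4$-manifold with $b_1(X)=0$, and choose
a Hermitian metric. Then $J$ makes $\Lambda^1$ and $\Lambda^0\oplus\Lambda^+$
into complex bundles, and the operator $\mathcal{D}_0=d^*\oplus d^+$ differs
from its complex linear part $\mathcal{D}_1$ by a term of order zero. Transport
the complex orientation of $\det\mathcal{D}_1$ along the linear path
$\mathcal{D}_t$ to $\det\mathcal{D}_0$. This defines Donaldson's orientation
$\fo(X,J)$ of $H^+(X)$, see~\cite{dona87}. It depends only on the homotopy
class of~$J$. We need two published results about it.

\begin{itemize}
\item[(T)] If $b^+(X)\geq2$ and $J$ is compatible with a symplectic form, the
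canonical spin$^c$ structure $\fs_J$ has $\SW(X,\fs_J,\fo(X,J))=1$. This is
Taubes's theorem~\cite{taub94}; for the sign see \cite{clo97} and
\cite[Section~13.3]{mcsa17}.
\item[(D)] If $J'$ is obtained by changing $J$ inside a ball by the non-trivial
element of $\pi_4(\mathrm{SO}(4)/\mathrm{U}(2))=\pi_4(S^2)$, then
$\fo(X,J')=-\fo(X,J)$. This is due to Donaldson~\cite{dona90}, see
also~\cite{clo97}.
\end{itemize}
A change of conventions would multiply (T) by a sign depending only on
$\chi(X)$ and $\sigma(X)$, which would not affect our argument.

We also need to know that $\fo(X,J)$ is compatible with cutting and pasting.
The proof is in Section~\ref{section:compute}.

\begin{lem}
\label{lem:excision}
Let $Y$ be a rational homology sphere. Let $A_1,A_2$ and $Q_1,Q_2$ be compact,
connected almost complex $4$-manifolds with $b_1=0$ and with boundary $Y$ and
$-Y$, respectively, whose structures all match along~$Y$. Assume that
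$b^+(Q_1)=b^+(Q_2)$. Orient the spaces $H^+(A_i)$ and $H^+(Q_j)$, and let
$e_{ij}=\pm1$ be the sign of $\fo(A_i\cup Q_j)$ relative to the orientation of
$H^+(A_i)\oplus H^+(Q_j)$. Then $e_{11}e_{22}=e_{12}e_{21}$.
\end{lem}

\section{Capped knots}
\label{section:capped}
We return to the setting of Section~\ref{section:delta}.

\subsection{A smooth filling}
Let $(Y,\xi_Y)$ be the result of Legendrian surgery along $L$, and $W$ the
corresponding Weinstein cobordism from $M$ to~$Y$. By
Lemma~\ref{lem:farey}(c) and \cite{giro00,hond00}, $(Y,\xi_Y)$ has a simply
connected, negative definite Stein filling $F$, namely a ball or a linear
plumbing. Put
\[ Z=F\cup_Y(-W),\qquad \partial Z=M.\]
This manifold is simply connected. It is negative definite, since $W$ is
positive definite for $\tb_{\Q}(L)>1$.

As $M$ and $Y$ are rational homology spheres, spin$^c$ structures glue uniquely
along them, and intersection forms split over~$\Q$. We give $Z$ the spin$^c$
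structure defined by the almost complex structures on $F$ and~$W$. Whenever
Weinstein handles or symplectic caps are attached to $Z$, we extend it by their
canonical spin$^c$ structure.

The core of the handle of $-W$ is a disc $D\subset Z$ with $\partial D=L$. It
has a neighbourhood $B=D\times D^2$ with $B\cap M=V$. The framing that $D$
induces on $L$ is the surgery framing, i.e.\ the contact framing minus one.
Choose a collar $M\times[0,1]\subset Z$, with $\partial Z=M\times\{1\}$, that
meets $B$ in $V\times[0,1]$ and $D$ in $L\times[0,1]$.

Let $G$ be the group of smooth paths $f=(f_t)_{t\in[0,1]}$ in $\Diff(M)$,
stationary near the ends, from the identity to a contactomorphism. It acts on
$M$ via $f_1$, and on $Z$ via $(x,t)\mapsto(f_t(x),t)$ in the collar. This
action preserves the spin$^c$ structure. Let $G_0\subset G$ be the subgroup of
contact isotopies. We regard $\delta_{\pm}$ and $\varphi$ as elements of~$G$.

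We say that $f\in G$ \emph{has $k$ twists} if the loop of plane fields
$f_t^*\xi$ is homotopic to a concatenation of $k$ twists. The path $ff'$ is
homotopic to $f_t$ followed by $f_1f'_t$. So a product of $k$ factors
$\delta_{\pm}$ has $k$ twists, and this remains true after multiplication by an
element of~$G_0$.

\subsection{Dual pairs}
A \emph{capped knot} $\kappa=(K,E)$ is a Legendrian knot $K\subset M$ together
with a connected, oriented, properly embedded surface $E\subset Z$ bounded
by~$K$. Surfaces that are isotopic relative to $K$ are identified. We write
$-\kappa$ for the capped knot with reversed orientations. When a Weinstein
handle is attached along $K$, its core and $E$ form a closed
surface~$\widehat{\kappa}$.

Two capped knots with disjoint knots are called \emph{dual} if, after attaching
the two handles, their closed surfaces are critical, have positive intersection
number, and lie (up to isotopy) in a punctured $S^2\times S^2$ on which
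$c_1^2=0$. The action of $G$ preserves duality. Duality also persists if the
two capped knots are moved independently by $C^{\infty}$-small elements of
$G_0$, since a small Legendrian isotopy of the link extends to a small ambient
contact isotopy.

We now define four capped knots. The first is $\lambda=(L,D)$. In the sphere
$\partial B$, the knots $L'$ and $L_{\pm}$ are unknotted. Let $D'$ and
$D_{\pm}$ be standard discs in $B$ bounded by them that are products in the
collar, and put $\lambda'=(L',D')$.

Let $K_{\pm}\subset V_{\pm}$ be the Legendrian connected sum of $L_{\pm}$ with
$m$ small right-handed trefoils, each having $\tb=1$ and $\rot=0$. There is a
cobordism of genus $m$ from $L_{\pm}$ to $K_{\pm}$ in
$V_{\pm}\times[\frac12,1]$. Substitute it for the annulus
$L_{\pm}\times[\frac12,1]\subset D_{\pm}$ to obtain a surface
$E_{\pm}\subset B$, and put
\[ \kappa_+=(K_+,E_+),\qquad \kappa_-=-(K_-,E_-).\]
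Since the isotopy $\delta_{\pm,t}$ is supported away from $V_{\pm}$, we have
\begin{equation}
\label{eqn:fixed}
\delta_+\kappa_+=\kappa_+,\qquad \delta_-\kappa_-=\kappa_-.
\end{equation}

\begin{lem}
\label{lem:dual}
The pairs $(\lambda,\lambda')$, $(-\lambda,-\lambda')$, $(\lambda,\kappa_+)$
and $(-\lambda,\kappa_-)$ are dual.
\end{lem}

\begin{proof}
We measure framings in $\partial B=S^3$. The contact framing of $L$ is $+1$.
So $L\cup L'$ is a Hopf link with linking number $+1$, and the contact framing
of $L'$ is $+1$ as well. Each stabilisation lowers the contact framing by~$1$,
and each trefoil raises it by~$2$. Hence $K_{\pm}$ also has contact
framing~$+1$, and all four handles are attached with framing~$0$.

The knot $L$ is a meridian of each of $L'$, $K_+$ and~$K_-$. A $0$-framed knot
together with a $0$-framed meridian describes a punctured $S^2\times S^2$, see
\cite[Section~5.2]{gost99}. So in each case $B$ and the two handles form such a
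manifold. It contains the two closed surfaces, which have square $0$ and
intersection number~$+1$.

The sphere $\widehat{\lambda}$ is the double of the core disc in
$(-W)\cup_MW$. There $c_1$ is pulled back from $W$ by the folding map, so
$c_1(\widehat{\lambda})=0$. This implies $c_1^2=0$ on each of the three copies
of $S^2\times S^2$. For a knot in $V$, the value of $c_1$ on the closed surface
is the rotation number relative to a trivialisation of the determinant line
bundle over~$B$, cf.~\cite{gomp98}. This number is $0$ for $L$, hence $0$ for
$L'$ and $\pm2m$ for~$K_{\pm}$. Thus $c_1(\widehat{\lambda}')=0$ and
$c_1(\widehat{\kappa}_{\pm})=2m>2m-2$. All the surfaces are therefore critical.
\end{proof}

The next lemma says that the smooth isotopy contained in an element of $G$
causes no ambiguity.

\begin{lem}
\label{lem:smale}
If $f\in G$ and $f_1$ is the identity on $V_{\pm}$, then
$f\kappa_{\pm}=\kappa_{\pm}$.
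\end{lem}

\begin{proof}
The exterior of $V_{\pm}$ is a solid torus, and the diffeomorphism group of a
solid torus relative to its boundary is connected. So the path $f_t$ is
homotopic, with fixed ends, to a loop at the identity followed by an isotopy
that is the identity on~$V_{\pm}$.

By~\cite{bona83} we may identify $M$ with the standard quotient of
$S^3\subset\mathbb{C}^2$ in such a way that $L_{\pm}$ is the image of a
coordinate circle. The inclusion $\mathrm{Isom}(M)\subset\Diff(M)$ is a
homotopy equivalence \cite{hatc83,hkmr12,bakl}. The fundamental group of a
compact Lie group is generated by loops in a maximal torus. So our loop is
homotopic to one in the torus of isometries induced by diagonal unitary
matrices, and these preserve the oriented knot~$L_{\pm}$.

Homotopic paths induce diffeomorphisms of $Z$ that are isotopic relative to the
boundary. We may therefore assume that $f$ maps $L_{\pm}\times[0,\frac12]$ to
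itself and is the identity on $V_{\pm}\times[\frac12,1]$. Then
$f(E_{\pm})=E_{\pm}$.
\end{proof}

\subsection{The closed manifold}
Consider finitely many capped knots whose knots are pairwise disjoint, at least
one of them of the form $f\lambda$ with $f\in G$. Let $\Lambda$ be the link
formed by these knots and by three Legendrian $(2,5)$-torus knots with $\tb=3$,
placed in disjoint Darboux balls away from the other components. Let
$W_{\Lambda}$ be the Weinstein cobordism obtained by attaching handles
along~$\Lambda$.

Every closed contact $3$-manifold has a simply connected strong symplectic
cap~\cite{emm22}. Let $C$ be such a cap for the upper boundary of
$W_{\Lambda}$, and put
\[ Q=W_{\Lambda}\cup C,\qquad X=Z\cup_MQ.\]
Then $X$ is simply connected, and the torus knots ensure that $b^+(X)\geq3$.
Let $\fs$ be the spin$^c$ structure on $X$, and fix a homology
orientation~$\fo$. We abbreviate $\ell(\widehat{\kappa})$ to $\ell(\kappa)$.

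\begin{prop}
\label{prop:closed}
We have $d(\fs)=-1$, and the levels in $X$ have the following properties.

{\rm (a)} If two of the capped knots, with any choice of orientations, are
dual, then they have the same level.

{\rm (b)} If $f\lambda$ is one of the capped knots, then
\[ e(f):=\ell(f\lambda)-\ell(-f\lambda)=\pm1.\]

{\rm (c)} If $f\lambda$ and $f'\lambda$ are among the capped knots, where $f$
has $k$ twists and $f'$ has $k'$ twists, then $(-1)^ke(f)=(-1)^{k'}e(f')$.
\end{prop}

\begin{proof}
Let $f\lambda$ be one of the capped knots. Attaching the handle along $f(L)$
first, we split $Q=W_f\cup Q_f$. The contactomorphism $f_1$ identifies $W$ with
$W_f$, and it makes $Q_f$ a symplectic cap for $(Y,\xi_Y)$. Hence
\[ X_f:=F\cup_YQ_f\]
is a closed symplectic manifold.

The diffeomorphism $f$ of $Z$ extends to an identification of
$Z\cup W=F\cup(-W)\cup W$ with $Z\cup W_f$. The manifold $Z\cup W$ is obtained
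from $F$ by attaching a $2$-handle, and a second one along a $0$-framed
meridian of the first. Equivalently, it is obtained by surgery along a circle
in the interior of $F$, with belt sphere~$\widehat{\lambda}$. As $F$ is simply
connected, we get $Z\cup W=F\#N$ relative to the boundary, where $N$ is an
$S^2$-bundle over $S^2$ with fibre $\widehat{\lambda}$, see
\cite[Section~5.2]{gost99}. Thus
\[ X=X_f\#N,\]
and the fibre of $N$ is the closed surface of~$f\lambda$.

Since $c_1(\widehat{\lambda})=0$, we have $(c_1|_N)^2=0$. The classes in the
summand $F$ differ from those in the original copy $F\subset Z$ only by
multiples of $\widehat{\lambda}$. So $\fs$ induces the canonical spin$^c$
structure on~$X_f$. It follows that $d(\fs)=0+(-2)+1=-1$, and levels are
defined. Part (a) is now Lemma~\ref{lem:side}.

Take as forward cone of $N$ the one whose boundary contains the oriented fibre.
Since $Z$ is negative definite, this choice amounts to an orientation $\omega$
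of the line $H^+(W)$, and hence to an orientation $\omega_f$ of $H^+(W_f)$. Let
$\mathfrak{q}_f$ be Donaldson's orientation of $H^+(X_f)=H^+(Q_f)$ for an
almost complex structure compatible with the symplectic form. Then
\[ \fo_f:=\omega_f\wedge\mathfrak{q}_f\]
is an orientation of $H^+(Q)=H^+(X)$. By Lemma~\ref{lem:side} we have
$e(f)=\ell_+(N)-\ell_-(N)$. So Proposition~\ref{prop:glue} and (T) give
\begin{equation}
\label{eqn:e}
e(f)=\begin{cases}
c & \text{if $\fo_f=\fo$,}\\
-c & \text{if $\fo_f=-\fo$,}
\end{cases}
\end{equation}
with a sign $c$ independent of~$f$. This proves~(b).

For (c) we compare $\fo_f$ with an orientation that does not involve~$f$.
Choose a compact, simply connected almost complex manifold $(A,J_A)$ with
boundary $M$ and with $\xi$ as the field of complex tangencies, see
\cite[Lemma~4.4]{gomp98} and its proof. We may assume that $J_A$ is
translation invariant on a collar $M\times[0,1]$, on which $G$ acts as before.
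Together with a compatible almost complex structure on $Q$, it defines an
almost complex structure $J$ on $A\cup Q$.

Use $f$ to identify $A\cup Q$ with $(A\cup W)\cup_YQ_f$. This replaces $J_A$ by
$f^*J_A$, whose complex tangencies along $M\times\{t\}$ are $f_t^*\xi$. Up to a
contractible choice, a positive almost complex structure on $M\times[0,1]$ is
the same as the path of its cooriented complex tangencies. Under this
correspondence, inserting a twist is the modification in~(D). So if $J^f$ is
the structure on $(A\cup W)\cup Q_f$ that uses $J_A$ itself on~$A$, then
\[ \fo(A\cup Q,J)=(-1)^k\,\fo\bigl((A\cup W)\cup Q_f,J^f\bigr).\]

Now apply Lemma~\ref{lem:excision} to the fillings $F$ and $A\cup W$ of $Y$ and
the caps $Q_f$ and $Q_{f'}$. Both caps have $b^+=b^+(X)-1$, and $H^+(F)=0$. The
lemma gives an orientation $\nu$ of $H^+(A\cup W)$, the same for $f$ and $f'$,
such that
\[ \fo\bigl((A\cup W)\cup Q_f,J^f\bigr)=\nu\wedge\mathfrak{q}_f.\]
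Write $\nu=\alpha\wedge\omega$, where $\alpha$ is an orientation of $H^+(A)$
(a sign if this space is zero). As $f$ acts trivially on $H^2(A)$, we obtain
\[ \fo(A\cup Q,J)=(-1)^k\,\alpha\wedge\fo_f,\]
and likewise for~$f'$. Hence $(-1)^k\fo_f=(-1)^{k'}\fo_{f'}$, and (c) follows
from~(\ref{eqn:e}).
\end{proof}

\section{The lens spaces $L(p,q)$}
\label{section:lens}
We can now state the main result.

\begin{thm}
\label{thm:main}
Let $\xi$ be an overtwisted contact structure on $M=L(p,q)$, $p\geq1$, and let
$L_0\subset(M,\xi)$ be an exceptional rational unknot. Then there are
contactomorphisms $\delta_+,\delta_-$ of $(M,\xi)$, each supported in a ball
and smoothly isotopic to the identity, with the following properties.

{\rm (a)} For $\varphi=\delta_-\delta_+$, the knots $\varphi^n(L_0)$, $n\in\Z$,
are pairwise not Legendrian isotopic.

{\rm (b)} The classes of $\delta_+$ and $\delta_-$ generate a subgroup
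$\Z_2*\Z_2$ of $\pi_0\Cont(M,\xi)$.

{\rm (c)} There is a loop of contact structures on $M$, based at $\xi$, that
has infinite order in the fundamental group of the space of contact
structures, but is contractible as a loop of plane fields.
\end{thm}

\begin{proof}
If $\tb_{\Q}(L_0)>1$, put $L=L_0$. Otherwise let $L$ be an exceptional
destabilisation of $L_0$. By Lemma~\ref{lem:farey} this exists, and it has
$\tb_{\Q}(L)>1$. Define $L_{\pm}$ and $\delta_{\pm}$ as in
Section~\ref{section:delta}. At least one of the knots $L_{\pm}$ is Legendrian
isotopic to an iterated stabilisation of $L_0$, and stabilisation is compatible
with isotopies and contactomorphisms. So (a) follows from the assertion
\begin{equation}
\label{eqn:claim}
\text{$\varphi^n(L_{\pm})$ is not Legendrian isotopic to $L_{\pm}$ for any
$n>0$.}
\end{equation}

Suppose that $\varphi^n(L_+)$ is Legendrian isotopic to $L_+$ for some $n>0$.
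By isotopy extension and the uniqueness of standard neighbourhoods, there is a
$\psi\in G_0$ such that $\psi\varphi^n$ is the identity on~$V_+$. By
Lemma~\ref{lem:smale},
\begin{equation}
\label{eqn:return}
\psi\varphi^n\kappa_+=\kappa_+.
\end{equation}

We connect $\lambda$ to $\varphi^n\lambda$ in two ways. For the first, define
$f^{(0)}=\mathrm{id}$ and
\[ f^{(j+1)}=\begin{cases}
f^{(j)}\delta_- & \text{for $j$ even,}\\
f^{(j)}\delta_+ & \text{for $j$ odd.}
\end{cases}\]
Then $f^{(j)}$ has $j$ twists, and $f^{(2n)}=\varphi^n$. Put
$\lambda_j=f^{(j)}\lambda$. By Lemma~\ref{lem:dual} and~(\ref{eqn:fixed}):
\begin{itemize}
\item for $j$ even, $f^{(j)}\kappa_-=f^{(j+1)}\kappa_-$ is dual to $-\lambda_j$
and to $-\lambda_{j+1}$;
\item for $j$ odd, $f^{(j)}\kappa_+=f^{(j+1)}\kappa_+$ is dual to $\lambda_j$
and to $\lambda_{j+1}$.
\end{itemize}

For the second, choose a path $\psi^s$, $s\in[0,1]$, in $G_0$ from the identity
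to~$\psi$. For $s'$ close to $s$, the capped knot $\psi^{s'}\varphi^n\lambda$
is dual to $\psi^s\varphi^n\lambda'$. By compactness of $[0,1]$, there is a
finite sequence of capped knots from $\lambda_{2n}$ to $\psi\varphi^n\lambda$
in which consecutive terms are dual. By~(\ref{eqn:return}), both
$\psi\varphi^n\lambda$ and $\lambda_0$ are dual to $\kappa_+$. So the sequence
can be continued to~$\lambda_0$.

Only finitely many capped knots occur in these two constructions. Move each of
them by a small generic element of $G_0$, with $\lambda_j$ and $-\lambda_j$
moved together, so that the underlying knots become pairwise disjoint. This
affects neither the dualities nor the numbers of twists. Form the closed
manifold $X$ for this collection and apply Proposition~\ref{prop:closed}.

The second construction gives $\ell(\lambda_{2n})=\ell(\lambda_0)$. On the
other hand, we have
\[ \ell(\lambda_j)-\ell(-\lambda_j)=(-1)^je,\qquad\text{where } e=\pm1.\]
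For $j$ even, the first construction therefore gives
\[ \ell(\lambda_{j+2})=\ell(\lambda_{j+1})=\ell(-\lambda_{j+1})-e
=\ell(-\lambda_j)-e=\ell(\lambda_j)-2e.\]
Hence $\ell(\lambda_{2n})=\ell(\lambda_0)-2ne$, which is a contradiction.

For $L_-$ we use $-\lambda$, $-\lambda'$ and $\kappa_-$ in the second
construction. This yields $\ell(-\lambda_{2n})=\ell(-\lambda_0)$, while the
first construction gives $\ell(-\lambda_{2n})=\ell(-\lambda_0)-2ne$. This
proves (\ref{eqn:claim}), and with it~(a).

By (a), the class of $\delta_-\delta_+$ in $\pi_0\Cont(M,\xi)$ has infinite
order. The classes of $\delta_{\pm}$ have trivial square, as we saw in
Section~\ref{section:delta}. In every proper quotient of $\Z_2*\Z_2$ the
product of the two generators has finite order, so (b) follows.

For (c), take the loop $\varphi_t^*\xi$. As a loop of plane fields it is
homotopic to a concatenation of two twists, hence contractible. If its $n$-fold
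iterate were contractible through contact structures, Gray stability would make
$\varphi^n$ contact isotopic to the identity.
\end{proof}

A space of Legendrian embeddings is separable and locally path connected, so it
has at most countably many components. This gives the following count.

\begin{cor}
Every coarse equivalence class of exceptional rational unknots in $L(p,q)$ is
the union of a countably infinite set of Legendrian isotopy classes.
\end{cor}

For example, in $L(p,1)$ the list of Geiges and Onaran~\cite{geon15} contains
$1$, $p+1$ or $2p$ coarse classes with $\tb_{\Q}=n+1/p$, according as $n=0$,
$n=1$ or $n\geq2$. Each of them splits into infinitely many isotopy classes,
and so does each class in the general list of~\cite{cemm}. Forgetting
orientations does not change this, for if $\varphi^n(L_0)$ is isotopic to
$-L_0$, then $\varphi^{2n}(L_0)$ is isotopic to~$L_0$.

\section{The $3$-sphere}
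\label{section:sphere}
The exceptional unknots in $S^3$ all lie in the overtwisted structure $\xi$
with $d_3(\xi)=1/2$, see \cite{elfr09,geon15}. Theorem~\ref{thm:main} shows
that $\pi_0\Cont(S^3,\xi)$ is infinite. In~\cite{voge18} this group is stated
to be $\Z_2\oplus\Z_2$, a result attributed there to Chekanov, and the number
of isotopy classes of oriented exceptional unknots with $\tb=1$ is stated to be
two. Our theorem is consistent with these numbers as lower bounds, but not as
upper bounds. Likewise, (\ref{eqn:claim}) with $m$ large exhibits loose unknots
of negative $\tb$, all violating the Bennequin inequality, that are not
determined up to isotopy by their classical invariants, contrary to the
classification summarised in~\cite{voge18}.

We have not located the step in~\cite{voge18} that is responsible for the
discrepancy. The following observation, which plays no role in our proofs,
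shows that the two numbers above are already incompatible with each other.

Let $L$ be an oriented exceptional unknot with $\tb=1$. A contact mapping class
that preserves the isotopy class of $L$ has a representative supported in the
exterior $V_2$ of~$L$. This is a tight solid torus with two longitudinal
dividing curves, so it is also the exterior of the unknot with $\tb=-1$ in
$(S^3,\xist)$. By~\cite{fmp}, the orbit map from $\Cont(S^3,\xist)$ to the
space of parametrised Legendrian unknots with $\tb=-1$ is a homotopy
equivalence, both spaces having the homotopy type of $\mathrm{U}(2)$. Hence the
contactomorphism group of $V_2$ relative to the boundary is connected. So the
isotopy class of $L$ has trivial stabiliser in $\pi_0\Cont(S^3,\xi)$, and a
group of order four would produce at least four isotopy classes.

\section{Some analysis}
\label{section:compute}
It remains to prove two lemmas from Sections \ref{section:levels}
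and~\ref{section:orient}.

\subsection{Proof of Lemma~\ref{lem:void}}
Suppose that $(A,\Phi)$ is a solution for adapted data. The closed real form
$\alpha=\rmi F_A-\eta$ represents the class~$a$. Write $s$ for the scalar
curvature, and $u_-=\max(-u,0)$ for the negative part of a function~$u$. In the
normalisation with $|q(\Phi)|^2=|\Phi|^4/8$, integrating the Weitzenb\"ock
formula gives
\[ \int|\Phi|^4\leq\int\bigl(s-C_0|\eta|\bigr)_-\,|\Phi|^2\]
with a universal constant~$C_0$. Hence
$8\|\alpha^+\|^2\leq\|(s-C_0|\eta|)_-\|^2$, which holds for reducible
solutions as well. Since $\|\alpha^+\|^2-\|\alpha^-\|^2=a^2$, we obtain
\begin{equation}
\label{eqn:energy}
\|\alpha\|^2\leq\tfrac14\bigl\|(s-C_0|\eta|)_-\bigr\|^2-a^2.
\end{equation}

On the cylinder we have $s=4\pi\chi(\Sigma)$. In case (i) we choose
$\varepsilon$ so small that $C_0|\eta|<8\pi$ there. Then the cylinder does not
contribute to the right-hand side of~(\ref{eqn:energy}). In case (ii) it
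contributes $4\pi^2(2\gamma-2)^2R$. Combining this with~(\ref{eqn:slice}), we
find
\[ \varepsilon^2R\leq C_1\qquad\text{or}\qquad
4\pi^2\bigl(c_1(\Sigma)^2-(2\gamma-2)^2\bigr)R\leq C_1,\]
respectively. Here $C_1$ depends only on $a^2$ and, continuously, on the data
outside the cylinder. Either inequality fails for $R$ large.

A round neck with $\eta=0$ has $s>0$, so it does not contribute to $C_1$,
whatever its length. On a manifold with a round cylindrical end, solutions of
finite energy decay exponentially in a suitable gauge. So the integrations by
parts remain valid, with $a^2$ replaced by the square of the restricted
class.\hfill\qed

\subsection{Proof of Lemma~\ref{lem:excision}}
Put $X_{ij}=A_i\cup Q_j$. Choose metrics and almost complex structures that are
translation invariant on a long neck $[-T,T]\times Y$, and the same there for
all four manifolds. The excision principle for determinant lines
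\cite[Section~3]{dona87}, \cite[Section~7.1]{dokr90} provides isomorphisms
\[ \det\mathcal{D}_t(X_{11})\otimes\det\mathcal{D}_t(X_{22})\cong
\det\mathcal{D}_t(X_{12})\otimes\det\mathcal{D}_t(X_{21})\]
that are continuous in $t\in[0,1]$ and preserve the complex orientations for
$t=1$. So the isomorphism for $t=0$ preserves the products of Donaldson's
orientations.

To identify this isomorphism, conjugate all the operators by a small real
exponential weight along the neck. This changes neither the determinant lines
nor complex linearity, and it makes $\mathcal{D}_0$ invertible on $\R\times Y$.
Choose the sign of the weight so that forms decay on the end of~$A_i$. Since
all first Betti numbers vanish, $\mathcal{D}_0$ is then injective on the four
cylindrical end manifolds, with cokernels
\[ H^0(A_i)\oplus H^+(A_i)\qquad\text{and}\qquad H^+(Q_j).\]
For $T$ large, linear gluing identifies the cokernel on $X_{ij}$ with the sum
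of these two spaces, and the excision isomorphism merely reorders the summands.

It follows that the sign $e_{11}e_{22}e_{12}e_{21}$ depends only on the numbers
$b^+(A_i)$ and $b^+(Q_j)$. It is therefore unchanged if we replace $Q_2$ by
$Q_1$, and then it equals~$+1$.\hfill\qed

\end{document}
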